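\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}

\begin{document}

\title[A finiteness theorem for Lefschetz fibrations]
{A finiteness theorem for Lefschetz fibrations and the positive factorization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a topological counterpart of the Parshin-Arakelov finiteness theorem. Lefschetz fibrations and pencils with given numerical data fall into finitely many classes under partial conjugations and Hurwitz moves, once these operations are allowed to act on subbundles.
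The proof is effective and applies to every orientable quadratic equation in a mapping class group.
It gives algorithms that decide whether a mapping class is a product of a given number of positive Dehn twists, whether a braid is quasipositive, and whether a planar open book supports a Stein fillable contact structure.
\end{abstract}

\maketitle

\section{Introduction}

Lefschetz pencils encode closed symplectic $4$-manifolds by positive factorizations in mapping class groups. Two basic problems are therefore to tell which numerical data are realized by a factorization, and to describe all the factorizations with the same data.
In the holomorphic category, Parshin~\cite{Parshin} and Arakelov~\cite{Arakelov} proved that a fixed base curve carries only finitely many nonisotrivial families of genus $g\geq2$ with prescribed critical values.

Smooth Lefschetz fibrations behave differently, as one sees from the Matsumoto-Cadavid-Korkmaz fibration.
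Twisted fiber sums of two copies of it give infinitely many total spaces~\cite{OS,Korkmaz}.
Hamada~\cite{Hamada} found maximal sets of disjoint $(-1)$-sections of this fibration and showed that it is supported by several nonisomorphic pencils. Lee and Serv\'an~\cite{LS} used those sections to construct infinitely many pencils with the same genus and number of base points on a single ruled surface.
Both infinite families arise by \textit{partial conjugation}, in which a subword of a factorization is conjugated by an element commuting with its product.
Auroux~\cite{Auroux} asked whether this operation relates factorizations with the same numerical invariants, and Lee and Serv\'an asked whether one manifold can carry infinitely many fibrations that it does not relate.

In this paper we show that all the failure of finiteness comes from regluings of this kind.
We allow partial conjugations and Hurwitz moves to act on a \textit{block}, which is a bundle of subsurfaces of the fibers. We prove that \textit{up to these block moves there are only finitely many Lefschetz fibrations with given fiber genus, base genus, number of critical points and number of marked $(-1)$-sections} (Theorem~\ref{thm:finite}).
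Pencils and surface bundles over surfaces are included, and nothing is assumed about the monodromy.

The bound we obtain is computable, so the existence problem becomes a finite one.
More generally, \textit{the solvability of orientable quadratic equations in mapping class groups is decidable} (Theorem~\ref{thm:equation}).
Thus one can decide whether a mapping class has a positive factorization of a given length, and the minimal number of singular fibers, studied in~\cite{KO,SY,BSS}, is a computable function of the fiber and base genera (Theorem~\ref{thm:length}).
We also deduce that \textit{quasipositivity of braids is decidable for every number of strands}, and that \textit{so is Stein fillability for planar open books} (Theorem~\ref{thm:braid}).
Orevkov solved the quasipositivity problem for $3$-braids~\cite{Orevkov3} and in some cases of small exponent sum, for instance in~\cite{Orevkov2}; as far as we know the general case was open.

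The closest earlier finiteness theorems are those of Bowditch~\cite{Bowditch} and Dahmani-Fujiwara~\cite{DF}. They concern purely pseudo-Anosov subgroups, a condition that no fibration with a critical point satisfies.
Divergent sequences of homomorphisms to mapping class groups were studied through actions on real trees by Behrstock-Dru\c{t}u-Sapir~\cite{BDS}.
Quadratic equations in hyperbolic groups were solved by Ol'shanskii~\cite{Olshanskii} and Grigorchuk-Lysionok~\cite{GL}. Our Lemma~\ref{lem:block} is a version of their results for the action on a curve graph, and it uses the idea of shortening by centralizers familiar from Rips-Sela~\cite{RS}.
The main new step is to assemble the large subsurface projections of Masur and Minsky into \textit{embedded} blocks, inside which such a shortening can be carried out.

We now fix the notation; see~\cite{GS} for generalities on Lefschetz fibrations, which we assume to be relatively minimal and injective on the critical set.
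Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $k$ boundary components and $p$ interior marked points. We assume that its \textit{complexity} $\xi(\Sigma)=3g-3+k+p$ is positive.
Elements of $\Mod(\Sigma)$ fix the boundary pointwise and may permute the marked points. Products are in functional order, and $t_c$ is the right-handed Dehn twist along $c$.
Given $c_1,\dots,c_n\in\Mod(\Sigma)$, an \textit{orientable quadratic equation} is an equation
\begin{equation}\label{eq:quadratic}
	[a_1,b_1]\cdots[a_h,b_h]\,(x_1c_1x_1^{-1})\cdots(x_nc_nx_n^{-1})=1
\end{equation}
in the unknowns $a_i,b_i,x_j$.
A solution is the monodromy of a $\Sigma$-bundle over a surface of genus $h$ with $n$ boundary components, trivialized along the boundaries of the fibers.

\begin{definition*}
Let $f:X\to B$ be a $\Sigma$-bundle, or a Lefschetz fibration with some disjoint sections, over an oriented surface.
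A \textit{block} consists of
\begin{itemize}
\item a compact connected surface $R$ with $\partial R\neq\emptyset$, and an immersion $\iota:R\to B$ that misses $\partial B$ and the critical values;
\item a bundle $E\to R$ whose fiber $Y$ is a compact connected surface, and an embedding $E\subset X$ that maps each fiber $E_r$ into the interior of $f^{-1}(\iota(r))$.
\end{itemize}
We require that $E$ miss the given sections and that $\partial_hE=\bigcup_r\partial E_r$ miss the marked points. The two \textit{block moves} are the following.
\begin{enumerate}
\item[(C)] \textit{Partial conjugation.} Take a simple closed curve $\gamma$ in the interior of $R$ and a bundle automorphism of $E|_\gamma$ that is the identity near $\partial_hE$. Cut $X$ along $E|_\gamma$ and reglue by this automorphism.
\item[(H)] \textit{Hurwitz move.} Take a diffeomorphism $\varphi$ of $R$ and a bundle isomorphism $\partial_h(\varphi^*E)\cong\partial_hE$, both equal to the identity near $\partial R$. Remove $E$ and glue in $\varphi^*E$ by this isomorphism.
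\end{enumerate}
\end{definition*}

The result is again a bundle or a Lefschetz fibration over $B$, unchanged near the singular fibers, the sections and the boundary.
The inverse of a block move is a block move. The Euler characteristic is preserved, and so is the signature, by Novikov additivity.
When $\iota$ is an embedding, (C) is an ordinary partial conjugation; if moreover $Y$ is an annulus, it is the fibered Luttinger surgery described in~\cite{Auroux}.
When $Y$ is a whole closed fiber, (H) only changes the identification of the base, as an ordinary Hurwitz move does.

Section~\ref{S:basic} collects the tools. Section~\ref{S:shortening} contains the main argument, which shortens an arbitrary solution of~\eqref{eq:quadratic} by block moves. The theorems are stated and deduced in Section~\ref{S:theorems}.

\section{Basic tools}\label{S:basic}

We say that a quantity is \textit{effectively bounded} in terms of some data if it is at most a computable function of these data. The topological type of $\Sigma$ is always among the data.

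\subsection{Subsurface projections}
We follow~\cite{MM1,MM2}.
A \textit{domain} is the isotopy class of a connected essential subsurface $Y\subset\Sigma$, possibly $\Sigma$ itself, which either has $\xi(Y)\geq1$ or is an annulus around an essential nonperipheral curve. For an annulus we put $\xi(Y)=0$.
We write $\partial Y$ for the multicurve formed by the boundary components that are nonperipheral in $\Sigma$, $\C(Y)$ for the curve graph, and $\pi_Y$ for the projection to it.
A multicurve \textit{cuts} $Y$ if its projection is nonempty, and $d_Y(x,y)$ is the diameter of $\pi_Y(x)\cup\pi_Y(y)$.
Two domains \textit{overlap} if the boundary of each cuts the other.
A proper subdomain has smaller complexity. Hence, if $W\neq Y$ and $\xi(W)\geq\xi(Y)$, then either $W$ and $Y$ are disjoint, or they overlap, or $Y\subsetneq W$; the last case requires $\xi(W)>\xi(Y)$.

The nonannular curve graphs are $\delta$-hyperbolic for a universal integer $\delta$~\cite{MM1,HPW}, where we use the four-point condition.
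The stable translation length on $\C(Y)$ of a pseudo-Anosov map of $Y$ has a positive lower bound that depends only on $Y$~\cite{MM1} and is explicit~\cite{GT}.

Fix a finite set $\mu$ of curves that fills $\Sigma$, and call its images under mapping classes \textit{markings}. A marking cuts every domain.
There is an integer $\kappa\geq1$ with the following properties, in which $x,y$ are markings, or multicurves cutting the domains concerned.
\begin{enumerate}
\item[(P1)] $d_Y(x,x)\leq\kappa$.
\item[(P2)] (Behrstock's inequality~\cite{Behrstock}.) If $Y$ and $W$ overlap, then $d_Y(x,\partial W)\leq\kappa$ or $d_W(x,\partial Y)\leq\kappa$.
\item[(P3)] (Bounded geodesic images~\cite{MM2}.) If $Y\subsetneq W$ and $d_Y(x,y)>\kappa$, then every geodesic in $\C(W)$ from $\pi_W(x)$ to $\pi_W(y)$ has a vertex that does not cut $Y$.
\item[(P4)] (Twisting~\cite[Section 2.4]{MM2}.) Let $Y$ be an annulus with core $c$. Then $d_Y(x,t_c^jx)$ differs from $|j|$ by at most $\kappa$, and $d_Y(x,t_c^\tau y)\leq\kappa$ for some $\tau\in\Z$. If $W$ is another annulus disjoint from $Y$, then $d_W(x,t_c^jx)\leq\kappa$.
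\end{enumerate}
The constant $\kappa$ is effectively bounded. Indeed, for curves these estimates hold with universal constants (see~\cite{Mangahas} for (P2) and~\cite{Webb} for (P3)), and the passage to markings is controlled by the intersection numbers within $\mu$. We also use the following fact.
\begin{enumerate}
\item[(P5)] If $f\in\Mod(\Sigma)$ satisfies $d_W(\mu,f\mu)\leq K$ for all domains $W$, then, modulo the central subgroup generated by the boundary twists, the word length of $f$ is effectively bounded in terms of $K$.
\end{enumerate}
Here word length refers to a standard finite generating set. The existence of a bound is part of the distance formula~\cite{MM2}. An explicit bound for the intersection number $i(\mu,f\mu)$ in terms of $K$ and $\Sigma$ is given in~\cite{Watanabe}, and the finitely many classes obeying such a bound can be listed.

The next lemma is the usual time order of~\cite{MM2}.

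\begin{lemma}\label{lem:order}
Let $x,y$ be markings. Any finite set of domains $Y$ of the same complexity with $d_Y(x,y)>10\kappa$ can be listed as $Y_1,\dots,Y_m$ so that, whenever $i<j$ and $Y_i,Y_j$ overlap,
\begin{equation}\label{eq:order}
 d_{Y_j}(x,\partial Y_i)\leq\kappa,\qquad d_{Y_i}(y,\partial Y_j)\leq\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Write $Y<Y'$ if they overlap and $d_{Y'}(x,\partial Y)\leq\kappa$.
In that case $d_{Y'}(y,\partial Y)>9\kappa$, so $d_Y(y,\partial Y')\leq\kappa$ by (P2), and $d_Y(x,\partial Y')>9\kappa$.
Thus overlapping domains are comparable in exactly one way.
If $Y<Y'<Y''$, then $d_{Y'}(\partial Y,\partial Y'')>8\kappa$. So $Y$ and $Y''$ overlap by (P1), and $d_{Y''}(\partial Y,\partial Y')\leq\kappa$ by (P2).
It follows that $d_{Y''}(x,\partial Y)\leq2\kappa$, which excludes $Y''<Y$.
Hence $<$ is a partial order, and we take a linear extension.
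\end{proof}

\subsection{Graphs in bounded position}
Let $R$ be a compact connected oriented surface and $P\subset R$ a finite set meeting every boundary component.
We consider embedded finite graphs that meet $P$ only in vertices, and meet $\partial R$ in a union of points of $P$ and of edges joining such points.

\begin{lemma}\label{lem:position}
Let $\Gamma,\Gamma'$ be such graphs and $\mathcal G$ a subgroup of finite index $N$ in the mapping class group of $R$ relative to $\partial R\cup P$.
Some element of $\mathcal G$ has a representative $\varphi$ for which the number of points of $\varphi(\Gamma')\cap\Gamma$ in the interior of $R$ is effectively bounded in terms of $(R,P)$, $N$ and the numbers of edges.
\end{lemma}

\begin{proof}
Up to homeomorphisms fixing $\partial R\cup P$ there are finitely many graphs with a given number of edges, and we can list representatives. Choose $f,f'$ taking $\Gamma,\Gamma'$ to members of the list.
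The set $f\mathcal Gf'^{-1}$ is a coset of a subgroup of index $N$, so it contains a word $w$ of length less than $N$ in a fixed finite set of Dehn twist generators.
Take $\varphi=f^{-1}wf'$, in general position. The bound is a maximum over the finite list of possible triples $(f\Gamma,f'\Gamma',w)$.
\end{proof}

\subsection{Centralizers}
Let $Y$ be a nonannular domain. Let $H$ be the group of isotopy classes of orientation-preserving diffeomorphisms of $Y$ that preserve the set of marked points, with no condition on the boundary. Let $H_0\subset H$ be the finite index subgroup preserving each boundary component.
The monodromy of a block with fiber $Y$ takes values in $H$.

\begin{lemma}\label{lem:realize}
Let $\gamma$ be an interior simple closed curve in the base of a block, with monodromy $\phi\in H$. Every $z\in H_0$ that commutes with $\phi$ is realized by a move {\rm(C)} along $\gamma$.
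\end{lemma}

\begin{proof}
As $z$ commutes with $\phi$, it extends to a bundle automorphism $\psi$ of the mapping torus $E|_\gamma$.
On each boundary torus $\psi$ preserves every fiber circle, so it is fiberwise isotopic there to a power of the twist along such a circle. It is enough to show that these exponents vanish.
Pass to an $m$-fold cover of $\gamma$ with $\phi^m\in H_0$; this multiplies the exponents by positive integers.
Lifts $\tilde z,\tilde\phi\in\Mod(Y)$ of $z$ and $\phi^m$ satisfy $\tilde z\tilde\phi\tilde z^{-1}=\tilde\phi\prod_i t_{\partial_i}^{k_i}$, where the $k_i$ are the new exponents up to sign.
The fractional Dehn twist coefficient at $\partial_i$ is a conjugacy invariant, and multiplication by this multitwist adds $k_i$ to it~\cite{IK}. So all $k_i$ are zero.
\end{proof}

\begin{lemma}\label{lem:centralizer}
There is a computable function $A(r)=A(Y,r)$ with the following property. If $\phi\in H$ moves each of two vertices $x,y\in\C(Y)$ by at most $r$, then $d(x,zy)\leq A(r)$ for some $z\in H_0$ commuting with $\phi$.
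\end{lemma}

\begin{proof}
We use the Nielsen-Thurston classification.

\textit{Pseudo-Anosov case.}
Replacing $\phi$ by an effectively bounded power, assume $\phi\in H_0$.
By the lower bound on translation lengths, the orbits of $x$ and $y$ are quasigeodesics with effectively bounded constants. They lie at finite Hausdorff distance, so by the Morse lemma this distance is effectively bounded. We take for $z$ a power of $\phi$.

\textit{Reducible case of infinite order.}
An effectively bounded power of $\phi$ is either a nontrivial multitwist or restricts to a pseudo-Anosov map of a proper subdomain.
Let $W$ be one of the twisting annuli, or that subdomain.
By (P4) or the bound on translation lengths, there is an effectively bounded $j$ with $d_W(c,\phi^jc)>\kappa$ for all curves $c$ cutting $W$.
By (P3), a geodesic from $x$ to $\phi^jx$ has a vertex that does not cut $W$. So $x$ is within $jr+1$ of a fixed component of $\partial W$ that is essential in $Y$. The same holds for $y$, and we take $z=1$.

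\textit{Finite order case.}
Regard boundary components and marked points as cusps, and realize $\phi$ as an isometry of a hyperbolic metric. Its order $m$ is effectively bounded.
We first find a $\phi$-invariant graph $\Theta_x$ with an effectively bounded number of edges, containing an essential curve or arc $b_x$ close to $x$.

Suppose that $Y$ has no cusp, and represent $x$ by a geodesic $a$.
If each translate different from $a$ meets $a$ at most once, put $\sigma=b_x=a$.
Otherwise let $\sigma\subset a$ be a minimal closed subarc with $|\sigma\cap\phi^j\sigma|\geq2$ for some $j$ with $\phi^ja\neq a$.
Two intersection points consecutive along $\sigma$ determine a simple closed curve $b_x\subset\sigma\cup\phi^j\sigma$ made of one arc of $a$ and one of $\phi^ja$. Such a \textit{bicorn} is essential, and it lies within a universal distance of a geodesic from $a$ to $\phi^ja$ in the curve graph~\cite[Section 2]{PS}.

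If $Y$ has a cusp, let $a$ be an oriented simple geodesic line between cusps, disjoint from $x$.
If its distinct translates are disjoint, put $\sigma=b_x=a$.
Otherwise let $\sigma$ be the smallest initial ray of $a$ that meets $\phi^j\sigma$ for some $j$ with $\phi^ja\neq a$.
Then $\sigma\cup\phi^j\sigma$ contains an embedded arc $b_x$ made of an initial ray of each line. Such a \textit{unicorn} is essential, and it lies within a universal distance of a geodesic from $a$ to $\phi^ja$ in the arc and curve graph~\cite{HPW,PhoOn}. That graph is uniformly quasi-isometric to $\C(Y)$.

In both situations the distance from $b_x$ to $x$ is effectively bounded, because $d(x,\phi^jx)\leq mr$.
By the minimality of $\sigma$, two translates of $\sigma$ on different geodesics meet in at most three points. Hence $\Theta_x=\bigcup_i\phi^i\sigma$ has an effectively bounded number of edges.
Construct $\Theta_y$ and $b_y$ in the same way.

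Apply Lemma~\ref{lem:position} to the images of $\Theta_x$ and $\Theta_y$ in $Y/\langle\phi\rangle$, with the cusps filled in and with $P$ the set of cusps and cone points.
For $\mathcal G$ take the classes having a lift that commutes with $\phi$ and fixes every cusp.
This is the stabilizer of one isomorphism class of $\Z/m$-covers with labeled cusps, so its index is effectively bounded.
We obtain $z\in H_0$ commuting with $\phi$ for which $i(b_x,zb_y)$ is effectively bounded. This bounds $d(x,zy)$.
\end{proof}

\section{Shortening of monodromies}\label{S:shortening}

Let $B$ be a compact oriented surface with a fixed triangulation, and let $X\to B$ be a $\Sigma$-bundle.
Identify the fiber over each vertex $v$ with $\Sigma$, and let $\mu_v$ be the copy of $\mu$ in it.
For an edge $e=[u,v]$ we trivialize the bundle over $e$ and put $d_W(e)=d_W(\mu_u,\mu_v)$.
We call $X$ \textit{$(q,K)$-short} if $d_W(e)\leq K$ whenever $\xi(W)\geq q$ or $e\subset\partial B$.
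The aim of this section is the following step of a downward induction on $q$.

\begin{proposition}\label{prop:step}
Let $0\leq q\leq\xi(\Sigma)$ and suppose that $X$ is $(q+1,K)$-short. Then a finite sequence of block moves, supported away from the fibers over the vertices, makes $X$ $(q,K'')$-short, where $K''$ is effectively bounded in terms of $K$ and the triangulation.
\end{proposition}

Here is the plan.
We first shorten a single block, measuring lengths only in the curve graph of its fiber.
We then show that the domains of complexity $q$ with large projections form disjoint blocks of bounded topology, and we shorten each of them.
Finally we check that the projections of complexity at least $q$ are then all bounded.
The moves may enlarge projections of smaller complexity without any control. Those are dealt with at the later steps of the induction.

\subsection{Shortening in one block}
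Let $E\to R$ be a block whose fiber $Y$ is a nonannular domain.
A \textit{label} at $r\in R$ is a vertex of $\C(E_r)$.
The \textit{length} $|\alpha|$ of a path $\alpha$ between labeled points is the distance between the two labels after parallel transport along $\alpha$. It depends only on the homotopy class of $\alpha$ relative to its endpoints.
Suppose that a finite set $P\subset\partial R$, meeting every boundary component, is labeled.
Block moves in $E$ do not affect these labels, nor the lengths of the segments into which $P$ cuts $\partial R$.

\begin{lemma}\label{lem:block}
Assume that the boundary segments have length at most $L$, and let $\alpha_1,\dots,\alpha_s$ be disjoint proper arcs with endpoints in $P$.
After finitely many moves {\rm(C)} and one move {\rm(H)} in $E$, all $|\alpha_i|$ are effectively bounded in terms of $L$ and the topological type of $(R,P)$.
\end{lemma}

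\begin{proof}
A \textit{spine} is a graph $\Gamma\subset R$ that contains $\partial R$, has $P$ as its set of boundary vertices, and has a single open disk as its complement. Its interior vertices carry arbitrary labels.
Among all spines, in all the bundles obtained from $E$ by sequences of moves (C), choose one of least total length, and then with the fewest edges.
Its interior vertices have valence at least three, so it has at most $n_0=|P|+3-3\chi(R)$ edges.

\textit{Step 1: the edges of $\Gamma$ have effectively bounded length.}
For an integer $S\geq1$ put
\[
 r=2n_0S,\qquad r'=r+8\delta,\qquad t=r'+A(r')+1,\qquad G(S)=2t+3r+2\delta ,
\]
with $A$ integer valued. Let $S_0=\max\{L,1\}$ and $S_{i+1}=G(S_i)$.
For some $S=S_i$ with $i\leq n_0$, no edge has length in $(S,G(S)]$.
Call an edge \textit{long} if its length exceeds $G(S)$. We show that there is no long edge.

Suppose otherwise. Cut $R$ along $\Gamma$ and trivialize the bundle over the resulting closed disk $D$, so that $\partial D$ gives a closed polygon in $\C(Y)$.
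Long edges are interior, so each occurs twice on $\partial D$, once in each direction.
Choose a geodesic between the labels of each long edge, and use its two images for the two occurrences.
Let $e_j=[u_j,v_j]$ be the long sides in cyclic order. Then
\[
 d(v_{j-1},u_j)\leq r,\qquad d(u_j,u_{j+1})>2(t+r)+2\delta .
\]
If all the Gromov products $(u_{j-1}|u_{j+1})_{u_j}$ were at most $t+r$, the four-point condition would give $(u_0|u_{j+1})_{u_j}\leq t+r+\delta$ by induction. Then $d(u_0,u_j)$ would increase strictly with $j$, which is impossible for a periodic sequence.
So for some $j$ we have $(u_{j-1}|v_j)_{u_j}>t$.
Let $w\in e_{j-1}$ be the point at distance $t$ from $v_{j-1}$, and $w'\in e_j$ the point at distance $t$ from $u_j$. Comparing both with a geodesic $[u_{j-1},u_j]$, we get
\[
 d(w,w')\leq r+8\delta=r' .
\]

Assume first that $e_{j-1}$ and $e_j$ come from different edges of $\Gamma$.
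Subdivide $e_{j-1}$ by a vertex labeled $w$, join this vertex to the terminal corner of $e_j$ by a chord of $D$, and delete the edge $e_j$.
The chord separates the two occurrences of the deleted edge on $\partial D$, so the result is a spine.
The chord has length at most $r'+|e_j|-t<|e_j|$, contrary to minimality.

Assume next that they are the two occurrences of one edge $e$.
A chord of $D$ joining the two copies of an interior point of $e$ closes up to a simple closed curve $\gamma$ that meets $\Gamma$ only in this point.
With a suitable orientation, its monodromy $\phi$ satisfies $\phi(v_{j-1})=u_j$ and $\phi(w)=w'$. So it moves both $v_{j-1}$ and $w$ by at most $r'$.
Lemma~\ref{lem:centralizer} gives $z\in H_0$ commuting with $\phi$ such that $d(v_{j-1},zw)\leq A(r')$.
By Lemma~\ref{lem:realize}, a move (C) along $\gamma$ changes the length of $e$ to
\[
 d(v_{j-1},zu_{j-1})\leq A(r')+|e|-t<|e|
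\]
and changes no other length. This again contradicts minimality.
Hence every edge has length at most $S_{n_0}$.

\textit{Step 2: the move {\rm(H)}.}
Let $E'$ be the minimizing bundle, and let $\widehat R\to R$ be the finite cover whose points are the boundary circles of the fibers.
The mapping classes of $R$ that lift to $\widehat R$ by a map equal to the identity near $\partial\widehat R$ form a subgroup $\mathcal G$. Its index is effectively bounded, as it is the stabilizer of an isomorphism class of covers relative to $P$.
Each $\varphi\in\mathcal G$ defines a move (H). Indeed, every component of $\widehat R$ has boundary, so the oriented circle bundle $\partial_hE'\to\widehat R$ is trivial, and we can use the product of the lift with the identity of the circle.

By Lemma~\ref{lem:position} we can choose $\varphi\in\mathcal G$ so that each $\varphi(\alpha_i)$ meets $\Gamma$ in at most $Q$ interior points, with $Q$ effectively bounded.
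Then $\varphi(\alpha_i)$ is homotopic to a path of at most $2n_0(Q+1)$ edges of $\Gamma$.
The length of $\alpha_i$ in $\varphi^*E'$ equals the length of $\varphi(\alpha_i)$ in $E'$, so it is at most $2n_0(Q+1)S_{n_0}$.
\end{proof}

\subsection{Blocks from large projections}\label{SS:blocks}
We begin the proof of Proposition~\ref{prop:step}. We may assume $K\geq10\kappa$.
Say that a domain $Y$ is \textit{large} on an edge $e$ if $\xi(Y)=q$ and $d_Y(e)>K$. No domain is large on a boundary edge.

\subsubsection{The number of large domains}
Fix an edge $e$, and let $\xi(W)>q$.
A geodesic in $\C(W)$ between the projections of the two markings has at most $K+1$ vertices.
By (P3), every large $Y\subset W$ is the annulus around one of these vertices or lies in a complementary component of one of them.
So the large domains in $W$ lie in at most $3(K+1)$ proper subdomains of $W$.
Starting from $\Sigma$ and iterating, we see that at most $(3K+3)^{\xi(\Sigma)}$ domains are large on $e$.

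\subsubsection{Pieces in a triangle}
Orient each edge $e$, and list its large domains as in Lemma~\ref{lem:order}, with $x$ and $y$ the initial and terminal markings.
Choose disjoint closed intervals $I(e,Y)$ in the interior of $e$ in this order.

Let $\Delta$ be a triangle. Trivialize the bundle over it, and identify $\Delta$ with a round disk, smoothly away from the vertices.
If $Y$ is large on at least one side of $\Delta$, let the \textit{piece} $R(\Delta,Y)$ be the convex hull of the one, two or three intervals $I(e,Y)\subset\partial\Delta$.

We claim that \textit{the pieces of two overlapping domains $Y,Y'$ are disjoint}.
Say that a vertex $v$ of $\Delta$ has type $Y$ if $d_{Y'}(\mu_v,\partial Y)\leq\kappa$, and type $Y'$ otherwise. In the latter case $d_Y(\mu_v,\partial Y')\leq\kappa$ by (P2).
On a side with both ends of type $Y$ we have $d_{Y'}\leq2\kappa$, so such a side carries no interval of $Y'$. The same holds with $Y$ and $Y'$ exchanged.
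If a side carries intervals of both domains, then by~\eqref{eq:order} the interval of $Y$ is the one nearer to the end of type $Y$.
Since both domains have pieces, both types occur, and exactly two sides have ends of different types.
Cutting these two sides at suitable points divides $\partial\Delta$ into an arc containing all the intervals of $Y$ and an arc containing all those of $Y'$. So the convex hulls are disjoint.

\subsubsection{Gluing the pieces}
Each interval $I(e,Y)$ lies on an interior edge, and so belongs to exactly one piece on each side of it.
Glue the disjoint union of all the pieces along these intervals and smooth the corners.
We obtain a compact surface $R$ immersed in $B$, whose number of pieces is effectively bounded.
The intervals are disjoint proper arcs cutting $R$ into disks, and their endpoints form a set $P$ that meets every boundary component.

Choose a smooth family of hyperbolic metrics on the fibers of $X$, with geodesic boundary and with cusps at the marked points.
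Over a point of $R(\Delta,Y)$, represent $Y$ by the subsurface with geodesic boundary, with thin boundary collars removed; if $q=0$, use a thin neighborhood of the core geodesic.
By the claim, different points of $R$ over the same point of $B$ carry domains that are distinct and do not overlap. These have the same complexity, so their representatives are disjoint.
Thus the components of $R$ are the bases of pairwise disjoint blocks in $X$.

\subsubsection{The effect of moves on an edge}
Let $e$ have markings $x,y$ and large domains $Y_1,\dots,Y_m$.
In a suitable trivialization over $e$, the blocks meet $X|_e$ exactly in the products $Y_i\times I(e,Y_i)$.
A sequence of moves in the blocks replaces each of these products by a $Y_i$-bundle with the same boundary. It therefore changes the transport backwards across $I(e,Y_i)$ by a mapping class $h_i$ supported in $Y_i$.
After the moves, the pair of markings on $e$ is
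\begin{equation}\label{eq:newedge}
 (x,\;h_1h_2\cdots h_m\,y).
\end{equation}
We will choose the moves so that, on every edge and for every $i$,
\begin{equation}\label{eq:goal}
 d_{Y_i}(x,h_iy)\leq K',
\end{equation}
with $K'$ effectively bounded.

\subsection{The case of nonannular domains: $q\geq1$}
Label each endpoint of $I(e,Y)$ by a vertex of $\pi_Y(\mu_v)$, where $v$ is the end of $e$ on the same side.
A boundary segment of $R$ is a chord of a piece $R(\Delta,Y)$. Its two labels come either from the same vertex of $\Delta$, or from vertices joined by one or two sides on which $Y$ is not large.
So its length is at most $2K$.
Apply Lemma~\ref{lem:block} to each component of $R$, with the intervals as the arcs $\alpha_i$.
Afterwards the length of $I(e,Y_i)$ is the distance from a vertex of $\pi_{Y_i}(x)$ to a vertex of $\pi_{Y_i}(h_iy)$. With (P1), this gives~\eqref{eq:goal}.

\subsection{The case of annuli: $q=0$}
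For an oriented edge $e$ with markings $x,y$, and an annulus $Y$ with core $c$, choose $\tau_Y(e)\in\Z$ with $d_Y(x,t_c^{\tau_Y(e)}y)\leq\kappa$. Give the reversed edge the opposite number.
By (P4), the sum of $\tau_Y$ around a triangle has absolute value at most $4\kappa$, and $|\tau_Y(e)|\leq K+2\kappa$ if $Y$ is not large on $e$.

Let $\Lambda\subset R$ be the graph with a vertex in each piece and an edge crossing each interval, oriented by means of the orientation of $B$.
The numbers $\tau_Y(e)$ of the large annuli form an integral $1$-chain $\tau$ on $\Lambda$, and the coefficients of $\partial\tau$ have absolute value at most $2K+8\kappa$.
Choose a maximal forest in $\Lambda$, and let $\zeta$ be the integral $1$-cycle that agrees with $\tau$ off the forest.
The chain $\tau-\zeta$ is supported in the forest and has boundary $\partial\tau$. So its coefficients have absolute value at most $2K+8\kappa$ times the number of pieces.

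The cycle $\zeta$ is an integral combination of embedded circles in $\Lambda$.
The structure group of an oriented annulus bundle reduces to rotations and flips, which commute with a symmetric model of the Dehn twist.
We can therefore perform a move (C) along each of these circles with the corresponding power of the twist.
With the appropriate sign, the total effect on an interval $I$ with core curve $c$ is $h=t_c^{\zeta(I)}$, and
\[
 d_Y(x,hy)\leq|\tau(I)-\zeta(I)|+2\kappa .
\]
This gives~\eqref{eq:goal}.

\subsection{The other domains}
It remains to bound the projections of the pair~\eqref{eq:newedge} to all domains $W$ with $\xi(W)\geq q$. We consider only such domains in this subsection.
Put $y_i=h_{i+1}\cdots h_m\,y$, so that $y_m=y$, and define
\[
 D_m=K,\qquad D_{i-1}=3D_i+2K+4\kappa+K' .
\]
We prove by downward induction on $i$ that
\begin{equation}\label{eq:induction}
 d_W(y_i,y)\leq D_i\ \text{ if }W\in\{Y_1,\dots,Y_i\},\qquad
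 d_W(y_i,x)\leq D_i\ \text{ otherwise}.
\end{equation}
For $i=m$ this follows from (P1), the hypothesis on $X$ and the definition of large domains. Assume it for some $i\geq1$.

We first show that
\begin{equation}\label{eq:near}
 d_W(y_i,\partial Y_i)\leq D_i+K+2\kappa\qquad\text{whenever $\partial Y_i$ cuts $W$.}
\end{equation}
If $W=Y_j$, this follows from~\eqref{eq:order} and~\eqref{eq:induction}, by passing through $y$ when $j<i$ and through $x$ when $j>i$.
Otherwise $d_W(x,y)\leq K$, and it is enough to see that $d_W(x,\partial Y_i)\leq K+2\kappa$.
If $Y_i\subsetneq W$, this follows from (P3) and (P1).
If $W$ overlaps $Y_i$, one of $x,y$ has $d_{Y_i}(\,\cdot\,,\partial W)>\kappa$, because $d_{Y_i}(x,y)>2\kappa$. That marking has $d_W(\,\cdot\,,\partial Y_i)\leq\kappa$ by (P2), and the estimate follows.

Now consider $y_{i-1}=h_iy_i$. There are three cases.
\begin{itemize}
\item If $W=Y_i$, then $d_W(x,h_iy_i)\leq d_W(x,h_iy)+d_W(y,y_i)\leq K'+D_i$.
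\item If $W\neq Y_i$ is disjoint from $Y_i$, then $d_W(y_i,h_iy_i)\leq\kappa$. For nonannular $W$ this holds because $h_i$ acts trivially on $\C(W)$. An annular $W$ occurs only when $q=0$, and then it holds by (P4).
\item If $\partial Y_i$ cuts $W$, it also cuts $h_i^{-1}W$, since $h_i$ fixes $\partial Y_i$. Applying~\eqref{eq:near} to both domains gives
\[
 d_W(y_i,h_iy_i)\leq d_W(y_i,\partial Y_i)+d_{h_i^{-1}W}(\partial Y_i,y_i)\leq2(D_i+K+2\kappa).
\]
\end{itemize}
In each case~\eqref{eq:induction} follows for $i-1$.

\subsubsection*{Summary}
For $i=0$, \eqref{eq:induction} says that all projections of complexity at least $q$ on the modified edge are at most $D_0$. This number is effectively bounded, because $m$ and $K'$ are.
The boundary edges have not been changed. This proves Proposition~\ref{prop:step}. \qed

\section{Finiteness theorems and the corresponding algorithms}\label{S:theorems}

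\subsection{Quadratic equations}
Consider equation~\eqref{eq:quadratic}, and fix a triangulation of the surface $B$ of genus $h$ with $n$ boundary components.
Take the bundle of any solution, and identify the fibers over the vertices with $\Sigma$. Transport along each edge is then an element of $\Mod(\Sigma)$, and the $a_i,b_i,x_j$ are products of such elements along fixed edge paths.
We can choose the identifications so that the transport is $c_j$ along one edge of the $j$-th boundary component and trivial along its other edges.

The projections on the boundary edges are now at most a number $K$ that is computable from the intersection numbers $i(\mu,c_j\mu)$ and does not depend on the solution.
No domain has complexity $\xi(\Sigma)+1$, so the bundle is $(\xi(\Sigma)+1,K)$-short.
Apply Proposition~\ref{prop:step} for $q=\xi(\Sigma),\dots,1,0$.
We reach the bundle of another solution, in which all projections on all edges are effectively bounded.
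By (P5), the new $a_i,b_i,x_j$ have effectively bounded word length up to boundary twists.

Boundary twists are central, so deleting them from the unknowns leaves a solution. Each deletion is an ordinary partial conjugation along a curve dual to the loop or path concerned, hence a move (C).
Since the word problem in $\Mod(\Sigma)$ is solvable, all tuples of bounded length can be tested. We have proved the following.

\begin{theorem}\label{thm:equation}
From $\Sigma$, $h$ and $c_1,\dots,c_n\in\Mod(\Sigma)$ one can compute a number $\ell$ with the following property.
The bundle of any solution of~\eqref{eq:quadratic} is transformed by finitely many block moves into the bundle of a solution whose entries all have word length at most $\ell$.
In particular, there is an algorithm that decides whether~\eqref{eq:quadratic} has a solution, and finds one if it does.
\end{theorem}

\subsection{Lefschetz fibrations and pencils}
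Take a Lefschetz fibration of genus $g\geq2$ over a closed surface of genus $h$, with $n$ critical points and $k$ disjoint $(-1)$-sections.
Remove neighborhoods of the sections, of the singular fibers and of one regular fiber.
What remains is the bundle of a solution of an equation of the form~\eqref{eq:quadratic}, where $\Sigma$ has genus $g$ and $k$ boundary components. Its coefficients are $n$ positive Dehn twists and the inverse of the boundary multitwist $t_{\delta_1}\cdots t_{\delta_k}$.
Conversely, such a solution determines the fibration together with its sections~\cite{GS,BH}.

There are finitely many conjugacy classes of Dehn twists, so only finitely many equations need to be considered. Block moves do not touch the removed pieces. Theorem~\ref{thm:equation} therefore gives our main result.

\begin{theorem}\label{thm:finite}
Let $g\geq2$ and $h,n,k\geq0$.
Up to isomorphism and block moves, there are only finitely many genus-$g$ Lefschetz fibrations over the closed oriented surface of genus $h$ that have $n$ critical points and are equipped with $k$ disjoint $(-1)$-sections.
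A finite list of monodromy factorizations containing a representative of every class can be computed from $(g,h,n,k)$.
\end{theorem}

For $h=0$ and $k\geq1$ this is a finiteness theorem for Lefschetz pencils with $k$ base points. For $n=k=0$ it is one for surface bundles over surfaces.

\begin{remark}\label{rmk:immersed}
Ordinary partial conjugations and Hurwitz moves would not suffice in Theorem~\ref{thm:equation}.
Let $\rho\in\Mod(\Sigma)$ have order three and cyclically permute three disjoint nonisotopic curves $d_0,d_1,d_2$.
If $u$ is a multitwist along these curves with exponent sum zero, then $u\rho$ is conjugate to $\rho$ by another such multitwist.
With $u_m=t_{d_0}^mt_{d_1}^{-m}$, the triples
\[
 \big(\rho,\ u_m\rho,\ (\rho^{-1}u_m^{-1}\rho)\rho\big),\qquad m\geq1,
\]
consist of conjugates of $\rho$ and have product $1$. They are pairwise nonconjugate, because the $u_m$ are.
The base is a three-holed sphere. There, ordinary partial conjugations do not change the conjugacy class of a triple, and Hurwitz moves have finite orbits on these classes.
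\end{remark}

\subsection{Positive factorizations}
Let $N(g,h)$ be the least positive number of critical points of a genus-$g$ Lefschetz fibration over the closed surface of genus $h$.

\begin{theorem}\label{thm:length}
There are algorithms that
\begin{enumerate}
\item decide, given $\Sigma$, $\phi\in\Mod(\Sigma)$ and $n$, whether $\phi$ is a product of $n$ positive Dehn twists;
\item compute the commutator length of any given element of the commutator subgroup of $\Mod(\Sigma)$;
\item compute $N(g,h)$ from $g\geq2$ and $h\geq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), apply Theorem~\ref{thm:equation} with $h=0$ and coefficients $t_{d_1},\dots,t_{d_n},\phi^{-1}$, where each $d_j$ runs over the finitely many topological types of curves.
For (2), use the single coefficient $\phi^{-1}$ and try $h=0,1,2,\dots$.
For (3), compute the list of Theorem~\ref{thm:finite} with $k=0$ and $n=1,2,\dots$ until it is nonempty.
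\end{proof}

In genus zero the length of a positive factorization is bounded in advance, so it need not be prescribed.
Recall that a braid is \textit{quasipositive}~\cite{Rudolph} if it is a product of conjugates of the standard generator $\sigma_1$.

\begin{theorem}\label{thm:braid}
There are algorithms that decide
\begin{enumerate}
\item whether a given braid, on any number of strands, is quasipositive;
\item whether the contact structure supported by a given planar open book is Stein fillable.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The braid group on $p$ strands is $\Mod(\Sigma)$ for a disk $\Sigma$ with $p$ marked points. We may assume $p\geq3$, so that $\xi(\Sigma)\geq1$.
A braid $\beta$ with exponent sum $n$ is quasipositive if and only if $n\geq0$ and~\eqref{eq:quadratic} is solvable with $h=0$, with $n$ coefficients equal to $\sigma_1$ and one further coefficient $\beta^{-1}$.

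(2) By Wendl's theorem~\cite{Wendl}, the contact structure supported by a planar open book $(\Sigma,\phi)$ is Stein fillable if and only if $\phi$ is a product of positive Dehn twists.
For each pair of boundary components, capping all the others defines a homomorphism from $\Mod(\Sigma)$ to the mapping class group $\Z$ of the annulus. Let $\lambda$ be the sum of these homomorphisms.
A homotopically nontrivial curve separates some pair, so $\lambda\geq1$ on every nontrivial positive twist.
A positive factorization of $\phi$ therefore has length at most $\lambda(\phi)$, and Theorem~\ref{thm:length}(1) applies.
If $\Sigma$ has at most three boundary components, there are only finitely many Dehn twists, and a direct search suffices.
\end{proof}

\section{Final Remarks}

\subsection*{Questions}
Remark~\ref{rmk:immersed} uses coefficients of finite order. It does not show that the more general moves are needed when the coefficients are Dehn twists.
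So Theorem~\ref{thm:finite} does not settle the question of Lee and Serv\'an in its literal form.

\begin{question}
For Lefschetz fibrations over $S^2$, does Theorem~\ref{thm:finite} hold with ordinary partial conjugations in place of block moves?
\end{question}

Our algorithm decides whether some fibration with given $(g,h,n)$ has $k$ disjoint $(-1)$-sections. A block move may change the underlying fibration, however. So the problem that~\cite{Hamada} solves for the Matsumoto-Cadavid-Korkmaz fibration is not covered in general.

\begin{question}
Can the maximal number of disjoint $(-1)$-sections of a given Lefschetz fibration be computed from its monodromy?
\end{question}

Finally, the bounds in Section~\ref{S:shortening} grow far too quickly for practical use. In particular, they do not tell us whether the $2g+4$ critical points of the Matsumoto-Cadavid-Korkmaz fibration realize $N(g,0)$ for large even $g$.

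\begin{question}
For fixed $\Sigma$, can the number $\ell$ in Theorem~\ref{thm:equation} be taken polynomial in the length of the equation?
\end{question}

\end{document}
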